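\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\p}{\psi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ddc}{dd^c}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\HBC}{H^{1,1}_{\mathrm{BC}}}
\DeclareMathOperator{\mv}{v}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rmk}[prop]{Remark}
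\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\title{Big Bott--Chern classes without the bounded mass property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the transcendental Grauert--Riemenschneider conjecture for semipositive forms: a compact complex manifold carrying a closed semipositive $(1,1)$-form of positive volume is bimeromorphic to a K\"ahler manifold. In dimension three we prove in full the more general conjectures of Demailly--P\u{a}un and Boucksom, on nef classes and on singular currents. In both settings this removes the bounded mass assumption from a theorem of Boucksom--Guedj--Lu. For singular currents in higher dimension we replace it with a weaker assumption. The main tool is a regularization of currents by polydiscs adapted to a flag of the tangent bundle, whose loss of positivity is exponentially small.
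\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $X$ be a compact complex manifold of dimension $n$. A class in $\HBC(X,\R)$ is \emph{big} if it contains a K\"ahler current. By \cite{DP04}, such a class exists exactly when $X$ is a \emph{Fujiki manifold}, that is, bimeromorphic to a compact K\"ahler manifold.

Siu \cite{Siu84} and Demailly \cite{Dem85} solved the Grauert--Riemenschneider conjecture by showing that a semipositive line bundle with $c_1^n>0$ is big. Two extensions to transcendental classes have been proposed. Demailly and P\u{a}un conjectured that a nef class with $\alpha^n>0$ is big \cite[Conjecture 0.8]{DP04}. Boucksom conjectured the same for the class of a closed positive current with $\int_XT_{ac}^n>0$ \cite[Conjecture 4.1]{B02}. Both conjectures contain the case of a smooth semipositive form.

These statements are proved in \cite{DP04,B02} when $X$ is K\"ahler, and integral classes are studied in \cite{Pop08}. Chiose \cite{Chi16} and Nguyen \cite{Ngu16} obtained cases in which $X$ carries a special Hermitian metric. The most general results I know are those of Guedj--Lu \cite{GL22} for nef classes and of Boucksom--Guedj--Lu \cite[Theorem C]{BGL} for currents. They assume the \emph{bounded mass property}: for a Hermitian form $\om$, the masses $\int_X(\om+\ddc u)^n$ of all bounded $\om$-psh functions $u$ are uniformly bounded. Xia and Zhang \cite{XZ26} have since shown that this property fails on a Hopf threefold. The recent transcendental Morse inequalities of \cite{Tos26,LMMQ} concern manifolds already known to be Fujiki.

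Our first result settles the semipositive case with no assumption on $X$.

\begin{thmA}
Let $X$ be a compact complex manifold of dimension $n$. Let $T$ be a closed positive $(1,1)$-current with bounded potentials, for instance a smooth closed semipositive form. If $\int_XT^n>0$, then $\{T\}$ is big, and $X$ is a Fujiki manifold.
\end{thmA}

For an arbitrary closed positive current, $T^n$ will denote the non-pluripolar product, whose mass may a priori be infinite. It dominates $T_{ac}^n$. Following Demailly \cite{Dem10}, we also consider the \emph{Morse volume}
$$
\mv(\alpha):=\inf_{\theta\in\alpha}\int_{\{\theta>0\}}\theta^n,
$$
where $\theta$ runs over the smooth representatives of $\alpha\in\HBC(X,\R)$. It dominates the lower volume of \cite{BGL}. Our second result proves both conjectures for threefolds.

\begin{thmB}
Let $X$ be a compact complex manifold of dimension $n=3$. For $\alpha\in\HBC(X,\R)$, the following are equivalent:
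\begin{itemize}
\item[(i)] $\alpha$ is big;
\item[(ii)] $\alpha$ contains a closed positive current $T$ with $\int_XT^n>0$;
\item[(iii)] $\mv(\alpha)>0$.
\end{itemize}
They hold if $\alpha$ is nef and $\alpha^3>0$. Moreover, {\rm(i)--(iii)} are equivalent in any dimension $n$ as soon as
\begin{equation}\tag{W}\label{equ:W}
\sup\left\{\int_X\frac{(\om+\ddc u)^{n-1}\wedge\om}{1-u}\ ;\ u\in\PSH(\om)\cap L^\infty,\ u\le0\right\}<+\infty.
\end{equation}
\end{thmB}

The bounded mass property implies \eqref{equ:W}, so this contains \cite[Theorem C]{BGL}. Condition \eqref{equ:W} is strictly weaker, since we show that it holds on every threefold.

Both theorems follow from criteria valid on all compact complex manifolds. For a pseudoeffective (psef) class $\{\theta\}$, let $V_\theta$ be the largest nonpositive $\theta$-psh function. We call $u\in\PSH(\theta)$ a \emph{barrier} if $u$ is bounded on $\{u>V_\theta-C\}$ for every constant $C$. Whether a barrier exists depends only on the class.

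\begin{thmC}
Let $X$ be a compact complex manifold of dimension $n$.
\begin{enumerate}
\item $X$ is Fujiki if and only if some class in $\HBC(X^{n+1},\R)$ has positive Morse volume.
\item A class in $\HBC(X,\R)$ is big if and only if it admits a barrier and contains a closed positive current $T$ with $\int_XT^n>0$.
\end{enumerate}
\end{thmC}

For $n\ge4$ we do not prove the two conjectures in full. For Boucksom's conjecture, the missing point is the existence of a barrier. For the conjecture of Demailly and P\u{a}un, one also needs a current of positive mass.

\smallskip

The proof rests on the following statement. Let $\cP(X)\subset\HBC(X,\R)$ be the linear span of the psef classes. A vector bundle is \emph{flagged} if it has a filtration by coherent subsheaves whose successive quotients have rank one and first Chern class in $\cP(X)$.

\begin{thmD}
If $T_X$ is flagged and some class in $\HBC(X,\R)$ has positive Morse volume, then $X$ is Fujiki.
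\end{thmD}

Here is the idea. Even without the bounded mass property, Monge--Amp\`ere masses on $\{u>-R\}$ grow only polynomially in $R$. This produces a current whose positivity at depth $R$ is of order $R^{-n}$. The regularization of \cite{Dem92} may lose more than that. We use instead polydiscs whose radii decrease quickly along a flag of $T_X$. At scale $e^{-R}$ they are independent of the chart up to an exponentially small error. Their radii transform like metrics on the line bundles of the flag, so the rest of the loss is a \emph{closed} form, which only changes the class. An induction on dimension deals with the analytic set where the potentials have large Lelong numbers. Finally, blowing up diagonals in $X^{n+1}$ yields a manifold that dominates $X$ and has flagged tangent bundle.

Several ingredients are borrowed. Suprema over polydiscs and their Legendre transforms are due to Kiselman \cite{Kis78,Kis94}, and we glue as in \cite{Dem92}. The use of the diagonal comes from \cite{DP04}. That a bound on $\int(\om+\ddc u)^{n-1}\wedge\om$ yields strict positivity is the principle behind \cite{Chi16,GL22,BGL}.

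\section{The Morse volume}

In this section we construct positive currents in classes of positive Morse volume, and show that the existence of such a class passes to hypersurfaces. Manifolds are compact and connected, $\om$ is a Hermitian form on $X$, and $\ddc=\frac i\pi\partial\bar\partial$. We write $\om_u=\om+\ddc u$, and likewise for other forms. A \emph{blow-up} is a finite composition of blow-ups with smooth centers.

\subsection{Background}

Besides Hironaka's theorems and standard properties of psh functions, we use the following facts.

\begin{itemize}
\item[(F1)] $X$ is Fujiki iff it carries a K\"ahler current, and then some blow-up of $X$ is K\"ahler \cite[\S3]{DP04}. The image of a Fujiki manifold under a surjective holomorphic map is Fujiki \cite{Var89}.
\item[(F2)] A $\theta$-psh function is a decreasing limit of $(\theta+\e_j\om)$-psh functions with analytic singularities, with $\e_j\to0$ \cite{Dem92}.
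\item[(F3)] If $f$ is smooth, the largest $\om$-psh function $w\le f$ is $C^{1,1}$, and $\om_w^n=0$ on $\{w<f\}$ \cite{CZ19}.
\item[(F4)] Let $O\subset\R^k$ be open and convex. If $G(x,\tau)$ is psh on $W\times(O+i\R^k)$, bounded below and independent of $\operatorname{Im}\tau$, then $\inf_\tau G(x,\tau)$ is psh on $W$ \cite{Kis78}.
\end{itemize}

Products of currents with bounded potentials are taken in the sense of Bedford--Taylor \cite{BT87}; see \cite[\S2.1]{BGL} for non-closed forms. They are local in the plurifine topology and continuous along decreasing sequences, which justifies the integrations by parts below. For $T=\theta_u\ge0$, the measure $T^n$ is the increasing limit of $\one_{\{u>-t\}}\theta_{\max(u,-t)}^n$. Mixed products are defined in the same way.

If $\ddc u\ge\gamma$, where $\gamma$ has $L^1$ coefficients, and $\chi$ is convex, nondecreasing and Lipschitz, then local convolution gives
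\begin{equation}\label{equ:kato}
\ddc\chi(u)\ge\chi'(u)\gamma,
\end{equation}
where $\chi'$ is the left derivative. Taking $\chi=\max(\cdot,-t)$, then using convolution and Fatou's lemma, we get $T^n\ge T_{ac}^n$.

Fix a Riemannian distance $d\le1$ on $X$. For an analytic subset $Z\subsetneq X$ we set
$$
L_Z:=1-\log d(\cdot,Z),\qquad L_\emptyset:=1.
$$

\begin{defi}
For a real $(1,1)$-form $\theta$, set $\theta^n_+:=\one_{\{\theta>0\}}\theta^n$, so that $\mv(\alpha)=\inf_{\theta\in\alpha}\int_X\theta^n_+$. We say that $X$ is \emph{Morse positive} if $\mv(\alpha)>0$ for some $\alpha\in\HBC(X,\R)$.
\end{defi}

At each point, $\theta^n_+$ depends continuously on $\theta$. The next lemma is standard. Applied to $\theta+\e\om$, it shows that $\mv$ dominates the lower volume of \cite{BGL}.

\begin{lem}\label{lem:env}
Let $\theta$ be a smooth real $(1,1)$-form, not necessarily closed, with $\PSH(\theta)\neq\emptyset$. Then $\int_X(\theta+\ddc V_\theta)^n\le\int_X\theta^n_+$.
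\end{lem}

\begin{proof}
Write $V=V_\theta$. Suppose first that $\theta_u\ge\e\om$ for some $u$ and $\e>0$. By (F2), $V$ is locally bounded on a Zariski open set, and by balayage $\theta_V^n$ is carried by $\{V=0\}$ \cite[\S2.4]{BGL}. Given $\delta>0$, each point has a neighborhood with a constant form $\beta\ge0$ such that $\theta+\beta\ge0$ and $(\theta+\beta)^n\le\theta_+^n+\delta\om^n$. There both $V\le0$ and $0$ are $(\theta+\beta)$-psh. The maximum principle \cite[Lemma 1.2]{GL22} gives $\one_{\{V=0\}}(\theta_V+\beta)^n\le(\theta+\beta)^n$. The claim follows as $\delta\to0$.

In general, $V_\e:=V_{\theta+\e\om}$ decreases to $V$. The function $\chi=\max(1+V/t,0)$ vanishes unless $V_\e\ge V>-t$. Locality and Bedford--Taylor convergence therefore give
$$
\int_X\chi\,\theta_V^n=\lim_{\e\to0}\int_X\chi\,(\theta+\e\om+\ddc V_\e)^n\le\int_X\theta^n_+,
$$
and we let $t\to\infty$.
\end{proof}

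\subsection{From mass bounds to positivity}

\begin{prop}\label{prop:pos}
Let $\theta$ be closed with $\mv(\{\theta\})>0$, let $Z\subsetneq X$ be analytic, and let $p\ge0$. Assume that
$$
M:=\sup_u\int_X(1-u/L_Z)^{-p}\,\om_u^{n-1}\wedge\om<+\infty,
$$
where $u\le0$ runs over bounded $\om$-psh functions. Then there are $c>0$ and a $\theta$-psh function $\p\le0$ such that
$$
\theta+\ddc\p\ge c\,(1-\p/L_Z)^{-p}\,\om.
$$
\end{prop}

\begin{proof}
The hypothesis does not depend on $\om$, so we assume $\theta\le\om$. Set $c=\mv(\{\theta\})/(2nM)$. For a form $\beta$ with eigenvalues $\lambda_1\le\dots\le\lambda_n$ relative to $\om$, and $j\ge1$, set
$$
F_j(\beta)=-\frac1j\log\Big(\frac1n\sum_ie^{-j\lambda_i}\Big)+\frac{\tr\beta}j.
$$
This operator is smooth, concave and uniformly elliptic. It satisfies
\begin{equation}\label{equ:Fj}
\lambda_1+\frac{\tr\beta}j\le F_j(\beta)\le\lambda_1+\frac{\log n+\tr\beta}j,
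\qquad F_j(\beta)\le\Big(\frac1n+\frac1j\Big)\tr\beta.
\end{equation}
Choose smooth bounded nondecreasing functions $h,k$ on $\R$, with $h(r)=(1-r)^{-p}$ and $k(r)=0$ for $r\le0$, and with $k(1)>n+1$. Choose smooth functions $1\le L_j\le L_Z$ converging pointwise to $L_Z$. The equation
\begin{equation}\label{equ:pde}
F_j(\theta+\ddc u_j)=c\,h(u_j/L_j)+k(u_j)+u_j/j
\end{equation}
has a smooth solution, by the continuity method. Indeed, multiply $h$, $k$ and the first term of $F_j$ by a parameter in $[0,1]$. At $0$ the equation is linear. The term $u_j/j$ makes all linearizations invertible and gives a $C^0$ bound. The $C^{2,\alpha}$ bound follows from the Krylov--Safonov and Evans--Krylov theorems \cite[Chapters 4, 6, 8]{CC95}.

At a maximum point of $u_j$ the left side of \eqref{equ:pde} is at most $n+1$, so $u_j\le1$. At a minimum point we find $u_j/j\ge-C$, with $C$ independent of $j$. Hence $\tr\theta_{u_j}\ge-C'$ by \eqref{equ:Fj}.

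We claim that $\max u_j>0$. Otherwise, let $w\le u_j\le0$ be the envelope given by (F3). Almost everywhere on $\{w<u_j\}$ the form $\om_w$ is degenerate, so $\theta_w\le\om_w$ is not positive definite. Almost everywhere on $\{w=u_j\}$ we have $\theta_w=\theta_{u_j}$. Where this form is positive, \eqref{equ:Fj} and \eqref{equ:pde} give $\lambda_1\le c(1-w/L_Z)^{-p}$. Since $\beta^n\le n\lambda_1\beta^{n-1}\wedge\om$ for $\beta>0$, we get
$$
\int_X(\theta_w)^n_+\le ncM=\tfrac12\mv(\{\theta\}).
$$
Now $w$ is a limit of smooth functions whose Hessians are uniformly bounded and converge almost everywhere. This contradicts the definition of $\mv$.

Thus $0<\max u_j\le1$, and $\tr\ddc u_j$ is uniformly bounded below. A subsequence of $(u_j)$ therefore converges in $L^1$ and almost everywhere to some $u\le1$. Integration against a Gauduchon metric conformal to $\om$ shows that $\tr\theta_{u_j}$ is bounded in $L^1$. By \eqref{equ:Fj},
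$$
\theta_{u_j}\ge\Big(c\,h(u_j/L_j)+\frac{u_j-\log n-\tr\theta_{u_j}}j\Big)\om.
$$
In the limit $\theta_u\ge c\,h(u/L_Z)\om$, and $\p=u-1$ is as required.
\end{proof}

\begin{defi}
An analytic subset $Z\subsetneq X$ is \emph{tame} if there is $C>0$ such that
$$
\int_{\{u>-KL_Z\}}\om_u^{n-1}\wedge\om\le CK^{n-1}
$$
for all $K\ge1$ and all bounded $\om$-psh functions $u\le0$.
\end{defi}

Tameness does not depend on $\om$ or $d$. Finite unions of tame sets are tame. The empty set is tame, by the Chern--Levine--Nirenberg inequality for $\max(u,-K)$.

\begin{cor}\label{cor:pos}
If $\theta$ is closed, $\mv(\{\theta\})>0$ and $Z$ is tame, there are $c>0$ and a $\theta$-psh function $\p\le0$ with
\begin{equation}\label{equ:pos}
\theta+\ddc\p\ge c\,(1-\p/L_Z)^{-n}\om.
\end{equation}
In particular, classes of positive Morse volume are psef.
\end{cor}

\begin{proof}
For $p=n$, the set $\{2^j\le1-u/L_Z<2^{j+1}\}$ contributes $O(2^{-j})$ to the integral defining $M$. For the last assertion take $Z=\emptyset$.
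\end{proof}

\subsection{Restriction to a hypersurface}

For a hypersurface $D$, we always choose a Hermitian metric on $\cO(D)$ for which the canonical section $\sigma$ satisfies $\ell:=\log|\sigma|\le-1$. Then $\ddc\ell=[D]-\Theta$ with $\Theta$ smooth, and $-\ell$ is comparable to $L_D$.

In this subsection $n\ge2$ and $D$ is smooth and connected. The next lemma imitates the filtration of sections by their vanishing order along $D$; compare \cite{WN24} in the K\"ahler case.

\begin{lem}\label{lem:cut}
Let $\theta$ be closed, and let $(\phi_s)_{0\le s\le S}$ be a continuous piecewise affine path in $C^\infty(X)$. Set $\beta_s=\theta-s\Theta+\ddc\phi_s$. For each $\e>0$ there is $\Phi\in C^\infty(X)$, with $\Phi-\phi_0$ constant near $D$, such that
$$
\int_X(\theta_\Phi)^n_+\le\int_X(\beta_S)^n_++n\int_0^Sds\int_D(\beta_s|_D)^{n-1}_++\e.
$$
\end{lem}

\begin{proof}
Start with the function $\phi_S+S\ell$ on $X\setminus D$. We treat the intervals $[a,b]$ on which the path is affine one at a time, from right to left. Suppose that the current function equals $\phi_b+b\ell$ near $D$, up to a constant. Set $w=\phi_b-\phi_a+(b-a)\ell$. Let $\chi$ be smooth and convex, with $\chi(r)=\max(r,0)$ for $|r|\ge1$. For $t$ large, replace $\phi_b+b\ell$ near $D$ by
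$$
\phi_a+a\ell+\chi(w+t)-t.
$$
Close to $D$ this is $\phi_a+a\ell$ up to a constant. The function changes only on $\{w+t<1\}$, whose volume tends to $0$ as $t\to\infty$. On that set the new form is
$$
\beta_s+\chi''(w+t)\,dw\wedge d^cw,\qquad s=a+(b-a)\chi'(w+t).
$$
Its top power is $\beta_s^n+n\chi''dw\wedge d^cw\wedge\beta_s^{n-1}$. Where it is positive, so is the restriction of $\beta_s$ to $\ker\partial w$.

In coordinates with $D=\{z_1=0\}$, the function $w-(b-a)\log|z_1|$ is smooth. Thus $\ker\partial w$ tends to $T_D$ as $z_1\to0$. Integrating in polar coordinates in $z_1$, with $s$ as radial variable, we see that the integral of $(\cdot)^n_+$ increases by at most
$$
n\int_a^bds\int_D(\beta_s|_D)^{n-1}_++o(1)
$$
as $t\to\infty$. After the last step $a=0$, and the function is smooth on $X$.
\end{proof}

\begin{prop}\label{prop:restr}
Assume that $X$ is Morse positive. Then:
\begin{itemize}
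\item[(i)] every blow-up of $X$ is Morse positive;
\item[(ii)] every smooth connected hypersurface $D\subset X$ is Morse positive;
\item[(iii)] restriction maps $\cP(X)$ into $\cP(D)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\mv(\alpha)>0$ and $\theta\in\alpha$.

(i) Let $\pi$ be the blow-up of a smooth connected center. Apply Lemma \ref{lem:cut} to $\pi^*\theta$ and the exceptional divisor, with $\phi_s=(s/S)\phi$ for an arbitrary smooth $\phi$. The function $\Phi$ descends to $X$. Letting $S,\e\to0$ gives $\mv(\alpha)\le\int(\pi^*\theta+\ddc\phi)^n_+$. Hence $\mv(\pi^*\alpha)\ge\mv(\alpha)$.

(ii) We claim that $\mv((\alpha-s\{D\})|_D)>0$ for at least two values of $s$. Suppose not, and fix $\e>0$. For $S$ large, $\alpha-S\{D\}$ has negative degree for a Gauduchon metric, so its Morse volume vanishes by Corollary \ref{cor:pos}. Choose $\phi_S$ with $\int_X(\beta_S)^n_+<\e$.

For all $s\in[0,S]$ with at most one exception, there is $\phi\in C^\infty(X)$ such that $\int_D((\theta-s'\Theta+\ddc\phi)|_D)^{n-1}_+<\e$ for $s'$ near $s$. On an interval of length $\e$ around the exception we take $\phi=0$. By compactness we get a step function $s\mapsto\phi_s$, ending at $\phi_S$, for which the double integral in Lemma \ref{lem:cut} is $O(\e)$. This remains true if the jumps are replaced by affine paths on short enough intervals. Hence $\mv(\alpha)=O(\e)$, a contradiction.

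(iii) By the claim and Corollary \ref{cor:pos}, $\{D\}|_D\in\cP(D)$. Let $\{\beta\}$ be psef on $X$. By (F2) there are $(\beta+\e_j\om)$-psh functions $u_j$ with analytic singularities, with $\e_j\to0$. Their generic Lelong numbers $\nu_j$ along $D$ are bounded, and we may assume $\nu_j\to\nu$. The function $u_j-\nu_j\ell$ restricts to a $(\beta-\nu_j\Theta+\e_j\om)$-psh function on $D$. Normalizing and passing to the limit, we find that $(\{\beta\}-\nu\{D\})|_D$ is psef. Thus $\{\beta\}|_D\in\cP(D)$.
\end{proof}

\section{Monge--Amp\`ere masses near an analytic set}

We now give a criterion for tameness. The point is that near a K\"ahler hypersurface there is a metric whose torsion decays like a power of the distance.

\begin{lem}\label{lem:tame}
A smooth hypersurface $D\subset X$ that admits a K\"ahler metric is tame.
\end{lem}

\begin{proof}
Choose $\om$ so that $\om|_D$ is K\"ahler. For $0<\e<e^{-1}$, set $r=(|\sigma|^2+\e^2)^{1/2}<1$. All constants below are independent of $\e$. In coordinates with $D=\{z_1=0\}$, direct computation gives
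$$
C^{-1}r^{-1}\,idz_1\wedge d\bar z_1-C\om\le\ddc r\le Cr^{-1}\,idz_1\wedge d\bar z_1+C\om.
$$
For a small fixed $c>0$, the form $\Om=\om+c\,\ddc r$ therefore satisfies
$$
\Om\ge\om/2,\qquad\int_X\Om^n\le C,\qquad|dz_1|_\Om\le Cr^{1/2}.
$$
The forms $d\Om=d\om$ and $\ddc\Om=\ddc\om$ restrict to zero on $D$. Each of their terms thus contains $dz_1$, $d\bar z_1$ or a coefficient $O(|z_1|)$. It follows that $|\ddc\Om^j|_\Om\le Cr^{1/2}$ for all $j$.

Let $w\le0$ be bounded and $\Om$-psh, and set $\mu_k=\Om_w^k\wedge\Om^{n-k}$ for $0\le k<n$. Expand $\mu_k$ in powers of $\ddc w$. For $j\ge1$ we have
$$
\int_X(\ddc w)^j\wedge\Om^{n-j}=\int_Xw\,(\Om_w-\Om)^{j-1}\wedge\ddc\Om^{n-j},
$$
and hence
\begin{equation}\label{equ:cln}
\int_X\mu_k\le C+C\sum_{i<k}\int_X|w|\,r^{1/2}\mu_i.
\end{equation}
By induction, $\int_X\mu_k\le C(1+\sup|w|)^k$. Applied to $\max(w,-t)$, this gives $\mu_k(\{w>-t\})\le Ct^k$ for $t\ge1$. So $\int_Xe^{w/4}\mu_k\le C$. If moreover $w\ge\log r$, then $|w|r^{1/2}\le|w|e^{w/2}\le Ce^{w/4}$, and \eqref{equ:cln} yields $\int_X\mu_{n-1}\le C$.

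Let now $u\le0$ be bounded and $\om$-psh, and let $K\ge1$. Since $\ddc\log r\ge-C\om$, the function $w=\eta\max(u/K,\log r)$ is $\Om$-psh for a small fixed $\eta\in(0,1/2)$. It satisfies $w\ge\log r$. On $\{u>K\log r\}$ we have $\Om_w\ge(\eta/K)\om_u$. Therefore
$$
\int_{\{u>K\log r\}}\om_u^{n-1}\wedge\om\le CK^{n-1},
$$
and we let $\e\to0$.
\end{proof}

\begin{prop}\label{prop:tame}
Assume that every smooth connected hypersurface in every blow-up of $X$ is Fujiki. Then every analytic subset $Z\subsetneq X$ is tame.
\end{prop}

\begin{proof}
We argue by induction on $\dim Z$, and may assume $Z$ irreducible. Take an embedded resolution of $Z$. The strict transform is the image of the exceptional divisor of its own blow-up, so it is Fujiki by (F1). Further blow-ups, with centers inside it, make it K\"ahler. Finally we blow it up.

We obtain a blow-up $\pi\colon Y\to X$, a smooth K\"ahler hypersurface $D\subset Y$ and an analytic subset $Z'\subsetneq Z$, with $\pi^{-1}(Z)=D\cup\pi^{-1}(Z')$. The \L ojasiewicz inequality gives $L_Z\circ\pi\le C\max(L_D,L_{Z'}\circ\pi)$. Hence
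$$
\pi^{-1}\{u>-KL_Z\}\subset\{u\circ\pi>-CKL_D\}\cup\pi^{-1}\{u>-CKL_{Z'}\}.
$$
On the first set the mass is $O(K^{n-1})$ by Lemma \ref{lem:tame}, applied with a Hermitian form $\om_Y\ge\pi^*\om$. On the second it is $O(K^{n-1})$ by induction.
\end{proof}

\section{Regularization along a flag}

This section proves Theorem D. We first reduce it to Theorem \ref{thm:reg}, whose proof occupies \S\S\ref{sec:setup}--\ref{sec:legendre}.

\subsection{Flagged bundles}

For a coherent sheaf $\cF$, consider the class of $c_1(\det\cF)$ modulo $\cP(X)$. It is additive in exact sequences. It vanishes on torsion sheaves, because divisor classes lie in $\cP(X)$. It is therefore preserved by morphisms that are generically isomorphisms.

\begin{lem}\label{lem:flag}
Let $E,E',E''$ be holomorphic vector bundles on $X$.
\begin{itemize}
\item[(i)] If a morphism $E\to E'$ is generically an isomorphism, then $E$ is flagged iff $E'$ is.
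\item[(ii)] If $0\to E'\to E\to E''\to0$ is exact, then $E$ is flagged iff $E'$ and $E''$ are.
\item[(iii)] The pull-back of a flagged bundle by a surjective holomorphic map is flagged.
\item[(iv)] If $E$ is flagged, its pull-back to some blow-up $Y$ has a complete flag of subbundles whose successive quotients have first Chern class in $\cP(Y)$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), take images or preimages of the filtration. In (ii), filtrations of $E'$ and $E''$ combine to one of $E$. Conversely, a filtration of $E$ induces filtrations of $E'$ and $E''$. Each of their graded pieces is either torsion or generically isomorphic, through the natural map, to the corresponding piece of $E$.

Let $\cF_i\subset E$ be the step of rank $i$. Its class modulo $\cP(X)$ is that of any line bundle mapping to $\Lambda^iE$ with generic image $\Lambda^i\cF_i$. This description is compatible with pull-back, which gives (iii). For (iv), principalize the vanishing ideals of the maps $\det\cF_i\to\Lambda^iE$.
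\end{proof}

\begin{thm}\label{thm:reg}
Assume that $n\ge2$, that $X$ is Morse positive, that $T_X$ is flagged, and that all proper analytic subsets of all blow-ups of $X$ are tame. Then some blow-up of $X$ carries a K\"ahler current.
\end{thm}

\begin{proof}[Proof of Theorem D, assuming Theorem \ref{thm:reg}]
We use induction on $n$, the case of curves being clear. By Proposition \ref{prop:restr} and Lemma \ref{lem:flag}, every blow-up $Y$ of $X$ is Morse positive and has flagged tangent bundle.

Let $D\subset Y$ be a smooth connected hypersurface. Choose a blow-up $\pi\colon Y'\to Y$ such that $\pi^*T_Y$ has a flag as in Lemma \ref{lem:flag}(iv) and the strict transform $D'$ of $D$ is smooth. By Proposition \ref{prop:restr}, $D'$ is Morse positive and $(\pi^*T_Y)|_{D'}$ is flagged. As $d\pi$ is invertible at a general point of $D'$, the bundle $T_{Y'}|_{D'}$ is flagged, and so is its subbundle $T_{D'}$. By induction $D'$ is Fujiki, hence so is $D$.

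Proposition \ref{prop:tame} now applies to every blow-up of $X$. We conclude by Theorem \ref{thm:reg} and (F1).
\end{proof}

\subsection{Preparation}\label{sec:setup}

\begin{lem}\label{lem:sup}
Let $u\le0$ be quasi-psh. The following estimates hold uniformly in $x$ and $0<r\le1$.
\begin{itemize}
\item[(i)] There is $C>0$ with $\sup_{B(x,r)}u\ge C(\log r-1)$.
\item[(ii)] For each $\eta>0$ there are an analytic set $Z\subsetneq X$ and $C>0$ with
$$
\sup_{B(x,r)}u\ge\eta\log r-CL_Z(x).
$$
\end{itemize}
If $\pi$ is a blow-up, then {\rm(ii)} holds for $u\circ\pi$ with the same $\eta$, and with any analytic set containing $\pi^{-1}(Z)$ and the exceptional locus.
\end{lem}

\begin{proof}
Set $q=2n/\eta$. By Nadel's coherence theorem, the set $Z$ where $e^{-qu}$ is not locally integrable is a proper analytic subset. The \L ojasiewicz inequality for generators of the multiplier ideal gives $k$ with $\int_Xe^{-qu-kL_Z}\om^n<\infty$. This integrability persists on a blow-up, after enlarging $Z$ as stated and increasing $k$.

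For $x\notin Z$, restrict the integral to the ball with center $x$ and radius $r'=\min(r,d(x,Z)/2)$. There $L_Z\le L_Z(x)+1$, so
$$
q\sup_{B(x,r)}u\ge2n\log r'-kL_Z(x)-C.
$$
Since $\log r'\ge\log r-L_Z(x)$, this proves (ii). For (i), use in the same way that $e^{-qu}$ is integrable for small $q$, by Skoda's theorem.
\end{proof}

We begin the proof of Theorem \ref{thm:reg}. Set $\eta=10^{-5}n^{-3}$. After replacing $X$ by a blow-up, we have the following data.
\begin{itemize}
\item A closed form $\theta$ with $\mv(\{\theta\})>0$.
\item A nonempty, possibly singular hypersurface $D$, with $\ell$ and $\Theta$ as before.
\item A Hermitian holomorphic bundle $E$ with a flag of subbundles $0=E_0\subset\dots\subset E_n=E$. We write $\Theta_i$ for the Chern form of the induced metric on $E_i/E_{i-1}$.
\item A holomorphic isomorphism $\iota\colon E\to T_X$ over $X\setminus D$, with $\|\iota^{\pm1}\|\le e^{-k\ell}$ for a constant $k$.
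\item Closed forms $\beta_i$ and nonpositive functions $a_i\in\PSH(\beta_i+\Theta_i)$, $b_i\in\PSH(\beta_i)$, such that
\begin{equation}\label{equ:small}
\sup_{B(x,r)}a_i\ge\eta\log r+k\ell(x),\qquad\sup_{B(x,r)}b_i\ge\eta\log r+k\ell(x).
\end{equation}
\end{itemize}
Indeed, $E$ is the pull-back of the original tangent bundle, and $\iota$ is the inverse of the differential. Lemma \ref{lem:flag}(iv) provides the flag. Each $\{\Theta_i\}$ is a difference of psef classes, which gives $a_i$ and $b_i$. We apply Lemma \ref{lem:sup}(ii) to $\sum(a_i+b_i)$, and blow up again so that the preimage of the resulting analytic set, together with all exceptional loci, lies in a hypersurface $D$.

Fix finitely many coordinate balls $U''\Subset U'\Subset U$ such that the $U''$ cover $X$. Near each $\overline U$ choose a holomorphic frame $e_1,\dots,e_n$ of $E$ with $e_i\in E_i$. Let $\f_i$ be the logarithm of the norm of $e_i$ in $E_i/E_{i-1}$, so that $\ddc\f_i=-\Theta_i$. We view $\xi_i=\iota e_i$ as a holomorphic map $U\setminus D\to\C^n$. For a closed form $\beta$, we write $\f_\beta$ for a smooth potential of $\beta$ near $\overline U$.

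\subsection{Polydiscs adapted to the flag}

For $x\in U'\setminus D$ and $t\in\R^n$, define in the coordinates of $U$
$$
P_U(x,t)=\Big\{x+\sum_i\zeta_i\xi_i(x)\ ;\ |\zeta_i|\le e^{t_i-\f_i(x)}\Big\}.
$$
We use the sup norm on $\R^n$, and set $\one=(1,\dots,1)$ and $\bm=(n+1,n+2,\dots,2n)$. Let $N$ be a large constant, depending only on the data of \S\ref{sec:setup}. We say that $(x,t,s)$ is \emph{$\kappa$-admissible} if
$$
x\notin D,\qquad s\le N\ell(x),\qquad|t-s\bm|\le\kappa|s|.
$$
Note that then $|s|\ge N$ and $|\ell(x)|\le|s|/N$.

\begin{lem}\label{lem:poly}
Let $(x,t,s)$ be $\frac14$-admissible. If $x\in U'$, then
$$
B(x,e^{3ns})\subset P_U(x,t)\subset B(x,e^s).
$$
If $x\in U_1'\cap U_2'$, then $P_{U_2}(x,t)\subset P_{U_1}(x,t+e^{s/4}\one)$.
\end{lem}

\begin{proof}
Admissibility gives
\begin{equation}\label{equ:gaps}
t_{i+1}-t_i\le s/2,\qquad2t_1-t_n\le5s/4.
\end{equation}
The set $P_U(x,t)$ lies between the balls of radii $C^{-1}e^{t_n+k\ell}$ and $Ce^{t_1-k\ell}$. This gives the first assertion for $N$ large.

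Mark the objects attached to $U_2$ with a prime. Then $e'_j=\sum_{i\le j}g_{ij}e_i$, where the $g_{ij}$ are bounded and $|g_{ii}|=e^{\f_i'-\f_i}$. Take a point $x+\sum\zeta'_j\xi'_j$ of $P_{U_2}(x,t)$, and apply Taylor's formula to the change of coordinates. In $U_1$ the point reads $x+\sum\zeta_i\xi_i$, with
$$
\zeta_i=g_{ii}\zeta_i'+\sum_{j>i}g_{ij}\zeta_j'+O(e^{2t_1-3k\ell}).
$$
By \eqref{equ:gaps}, $|\zeta_i|\le e^{t_i-\f_i}(1+Ce^{s/2})$. For $N$ large, $Ce^{s/2}\le e^{s/4}$.
\end{proof}

For a closed form $\beta$ and a $\beta$-psh function $u\le0$, set
$$
u^U(x,t)=\sup_{P_U(x,t)}(u+\f_\beta)-\f_\beta(x).
$$
We regard functions of $(x,t)$ as functions of the complex variables $(x,\tau)$, where
$$
t_i=\operatorname{Re}\tau_i+\f_i(x).
$$
Plurisubharmonicity always refers to $(x,\tau)$. In these variables $\ddc t_i=-\Theta_i$.

\begin{lem}\label{lem:uU}
Near $\frac15$-admissible points, $u^U$ is continuous, convex in $t$ and nondecreasing in each $t_i$, and $u^U+\f_\beta(x)$ is psh. There is a constant $C_u$ such that:
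\begin{itemize}
\item[(i)] on the $\frac15$-admissible set, $-C_u|s|\le u^U\le C_u$, and $u^U$ is $C_u$-Lipschitz in $t$;
\item[(ii)] on the $\frac18$-admissible set, $|u^{U_1}-u^{U_2}|\le C_ue^{s/4}$.
\end{itemize}
If $u$ is one of the $a_i$ or $b_i$, then in {\rm(i)} we have $|u^U|\le4n\eta|s|$, and the Lipschitz constant is at most $1/(100n^2)$.
\end{lem}

\begin{proof}
The function $u^U+\f_\beta(x)$ is the supremum over $|\zeta_i|\le1$ of the psh functions
$$
(u+\f_\beta)\Big(x+\sum\zeta_ie^{\tau_i}\xi_i(x)\Big).
$$
It is upper semicontinuous, hence psh. It does not depend on $\operatorname{Im}\tau$, so it is convex in $t$. Monotonicity is clear. For $\e>0$ and $x'$ close to $x$, the set $P_U(x',t)$ lies between $P_U(x,t-\e\one)$ and $P_U(x,t+\e\one)$. This gives continuity.

We have $u^U=\sup_{P_U}u+O(e^s)$. Lemmas \ref{lem:poly} and \ref{lem:sup}(i), and \eqref{equ:small} in the case of $a_i$ and $b_i$, give the stated bounds for $u^U$ on the whole $\frac14$-admissible set. By convexity, the Lipschitz constant at a $\frac15$-admissible point is at most $20/|s|$ times the oscillation of $u^U$ on the cube $|t-s\bm|\le|s|/4$. For $a_i$ and $b_i$ this is at most $160n\eta\le1/(100n^2)$. For fixed $x$, the admissible values of $t$ form a convex set, so the Lipschitz bounds are global. Finally, (ii) follows from (i) and Lemma \ref{lem:poly}.
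\end{proof}

Set $Q^U=\sum_i|e^{\tau_i}\xi_i(x)|^2$. This function is psh and nondecreasing in each $t_i$, and it is at most $e^s$ at $\frac14$-admissible points. For a $\theta$-psh function $\p\le0$, the function
$$
\hat\p^U:=\p^U+Q^U
$$
therefore satisfies the conclusions of Lemma \ref{lem:uU}, with a constant that we denote by $C_\p$. It also retains the strict positivity of $\p$.

\begin{lem}\label{lem:gain}
Let $\p\le0$ satisfy \eqref{equ:pos} for a nonempty analytic set $Z$. There is $c'>0$ with the following property. Let $(x,t,s)$ be $\frac18$-admissible, with $x\in U'$ and $|s|\le KL_Z(x)$ for some $K\ge1$. Then
$$
\hat\p^U+\f_\theta(x)-c'K^{-n}|x|^2
$$
is psh near $(x,t)$.
\end{lem}

\begin{proof}
Set $P=P_U(x,t)$, $B=B(x,2e^s)$ and $\delta=c'K^{-n}$, with $c'\le1/(2n)$. As $N$ is large, $\f_\theta$ and $|z|^2$ oscillate by at most $1/4$ on $B$. On $B$ we also have
$$
L_Z\ge\tfrac13\min(L_Z(x),|s|)\ge|s|/(3K).
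$$
Let $g=\p+\f_\theta-2\delta|z|^2$ and $\mu=\sup_Pg-1$. On $B\cap\{g>\mu\}$ we have $\p\ge\sup_P\p-2\ge-C|s|$, hence $1-\p/L_Z\le C'K$. By \eqref{equ:pos} and \eqref{equ:kato}, the function $\tilde g=\max(g,\mu)$ is psh on $B$ if $c'$ is small enough.

Moreover $\sup_P(\p+\f_\theta)\ge\frac12+\sup_B(\mu+2\delta|z|^2)$. By continuity, near $(x,t)$ we therefore have
$$
\p^U+\f_\theta(x)=\sup_{|\zeta_i|\le1}\big(\tilde g(y)+2\delta|y|^2\big),\qquad y=x+\sum\zeta_ie^{\tau_i}\xi_i(x).
$$
Since $|dx|^2\le2|dy|^2+2n\sum|d(e^{\tau_i}\xi_i)|^2$, the function $2|y|^2+2nQ^U-|x|^2$ is psh for each $\zeta$. As $2n\delta\le1$, the lemma follows.
\end{proof}

\subsection{Construction of a K\"ahler current}\label{sec:legendre}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
\emph{Step 1: choice of the constants.} We make the following choices, in this order.
\begin{enumerate}
\item As $D$ is tame, Corollary \ref{cor:pos} gives $\p_0$ satisfying \eqref{equ:pos} for $D$. Choose $K_0\ge1$ with $-2N\ell\le K_0L_D$, and let $\delta_0=c'K_0^{-n}$ be given by Lemma \ref{lem:gain}. Set $A=4(C_{\p_0}+1)$.
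\item Choose $0<\lambda<1$ such that $\delta_0|x|^2-4\lambda N\ell$ is psh on each $U\setminus D$.
\item Apply Lemma \ref{lem:sup}(ii) to $\p_0+A\sum(a_i+b_i)$, with $\lambda/(12n)$ in place of $\eta$. Let $Z$ be the resulting analytic set, enlarged to contain $D$.
\item As $Z$ is tame, there is $\p_1$ satisfying \eqref{equ:pos} for $Z$. Choose $\e>0$ with $\e C_{\p_1}\le\lambda/4$.
\end{enumerate}
The last parameter is a large number $R\ge1$. The constants $C,c,C_1$ below do not depend on $R$.

Set $\rho=\max(R,-2N\ell)$. For $x\notin Z$, consider the convex set
$$
\cA(x)=\big\{(t,s)\ ;\ s\le-\rho(x)/2,\ |t-s\bm|\le|s|/8\big\}.
$$
It does not depend on the chart, and its points are $\frac18$-admissible. For $x\in U'\setminus Z$ and $(t,s)\in\cA(x)$, define
\begin{equation}\label{equ:G}
\begin{split}
G^U=\hat\p_0^U+\e\hat\p_1^U&+A\sum_i\max\big(t_i-m_is+2b_i^U,\ m_is-t_i+2a_i^U\big)\\
&+\lambda\max(-s,\ s+2\rho),
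\end{split}
\end{equation}
where $m_i=n+i$. This function is continuous, and convex in $(t,s)$. We set
$$
w^U(x)=\inf_{\cA(x)}G^U(x,\cdot).
$$

\smallskip
\emph{Step 2: location of the minimizers.} Fix $x$, and rewrite \eqref{equ:G} as
$$
G^U=H(t)+A\sum_i|t_i+b_i^U-a_i^U-m_is|+\lambda(\rho+|s+\rho|),
$$
where $H=\hat\p_0^U+\e\hat\p_1^U+A\sum(a_i^U+b_i^U)$. By Lemma \ref{lem:uU}, $H$ is nondecreasing in each $t_i$, and its Lipschitz constant is at most $A/4+A/50<A/2$.

For fixed $s$, the map $t\mapsto s\bm+(a_i^U-b_i^U)_i$ is $1/(50n^2)$-Lipschitz. It sends the cube $|t-s\bm|\le|s|/8$ into the cube $|t-s\bm|\le|s|/16$. Let $t(s)$ be its fixed point. Then
$$
\sum_i|t_i+b_i^U-a_i^U-m_is|\ge\tfrac12|t-t(s)|,
$$
so $t(s)$ is the only minimizer of $G^U$ for this value of $s$. Furthermore,
$$
|t(s)-t(s')-(s-s')\bm|\le\frac{|t(s)-t(s')|}{50n^2}.
$$
This gives $|t(s)-t(s')|\le4n|s-s'|$, and then shows that each $t_i(s)$ increases with $s$. Hence $H(t(s))$ is nondecreasing, and every minimizer of $G^U$ has $s\le-\rho$.

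By choices (3) and (4) and Lemma \ref{lem:poly},
$$
-\frac\lambda2|s|-CL_Z(x)\le H\le C.
$$
Thus $G^U\ge\frac\lambda2|s|-CL_Z(x)$. Evaluating at $s=-\rho$, $t=t(s)$, we also get
\begin{equation}\label{equ:upper}
w^U\le\lambda\rho+C.
\end{equation}
Since $-\ell\le CL_Z$, the minimizers form a nonempty compact convex subset of the interior of $\cA(x)$, on which
\begin{equation}\label{equ:range}
\rho(x)\le|s|\le CR\,L_Z(x).
\end{equation}

\smallskip
\emph{Step 3: positivity.} We treat $s$ as the real part of one more complex variable. Consider the closed form
$$
\gamma=(1+\e)\theta+A\sum_i(2\beta_i+\Theta_i).
$$
We claim that $G^U+\f_\gamma(x)-cR^{-n}|x|^2$ is psh near each minimizer $(x,t,s)$.

As $\ddc t_i=-\Theta_i$, both entries of the $i$-th maximum in \eqref{equ:G} are $(2\beta_i+\Theta_i)$-psh. By \eqref{equ:range} and Lemma \ref{lem:gain}, the function $\e(\hat\p_1^U+\f_\theta)-cR^{-n}|x|^2$ is psh near the minimizer. It remains to see that
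$$
\hat\p_0^U+\f_\theta+\lambda\max(-s,s+2\rho)
$$
is psh there. If $s<-\rho(x)$, the maximum locally equals $-s$. If $-2N\ell(x)<R$, then $\rho$ is locally constant. Both cases are clear. In the remaining case, $|s|=-2N\ell(x)\le K_0L_D(x)$. Then $\hat\p_0^U+\f_\theta-\delta_0|x|^2$ is locally psh by Lemma \ref{lem:gain}, while $\lambda\max(-s,s+2\rho)+\delta_0|x|^2$ is psh by choice (2). This proves the claim.

Fix $x_0\in U'\setminus Z$. In the variables $(\operatorname{Re}\tau,s)$, let $O$ be a small bounded convex neighborhood of the set of minimizers at $x_0$. For $x$ close to $x_0$, we have $\overline O\subset\cA(x)$, the claim applies on $O$, and the minimum of $G^U(x,\cdot)$ on $\overline O$ is not attained on $\partial O$. By convexity, this minimum is $w^U(x)$. The minimum principle (F4) now gives
$$
\gamma+\ddc w^U\ge cR^{-n}\om\quad\text{on }U'\setminus Z.
$$

\smallskip
\emph{Step 4: gluing.} On $\cA(x)$ we have $s\le-R/2$. Lemma \ref{lem:uU}(ii) therefore gives
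$$
|w^{U_1}-w^{U_2}|\le C_1e^{-R/8}\quad\text{on }(U_1'\cap U_2')\setminus Z.
$$
Choose $\chi_U\in C_c^\infty(U')$ equal to $1$ on $U''$, and set
$$
w(x)=\max_{U'\ni x}\big(w^U(x)+2C_1e^{-R/8}\chi_U(x)\big).
$$
Near $\partial U'$, the term indexed by $U$ does not achieve the maximum. Hence
$$
\gamma+\ddc w\ge(cR^{-n}-Ce^{-R/8})\om\quad\text{on }X\setminus Z.
$$
Fix $R$ so large that the coefficient on the right is positive. By \eqref{equ:upper}, $w+2\lambda N\ell$ is bounded above, so it extends across $Z$ as a quasi-psh function. Then
$$
\gamma+2\lambda N\Theta+\ddc(w+2\lambda N\ell)
$$
is a K\"ahler current.
\end{proof}

\section{Characterizations of big classes}

We now deduce Theorems A, B and C. They are elementary for curves, so we assume $n\ge2$.

\subsection{Blowing up the diagonals}

\begin{prop}\label{prop:diag}
If $X^{n+1}$ is Morse positive, then $X$ is Fujiki.
\end{prop}

\begin{proof}
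Let $\PP(T_X)$ be the bundle of lines in $T_X$. Let $Y_i$ be the fiber product over $X$ of $i$ copies of $\PP(T_X)$, with $Y_0=X$. For $0\le i\le n$, set $W_i=Y_i\times X^{n-i}$, and let $p\colon W_i\to Y_i\to X$ be the projection.

For $i<n$, consider the submanifold of $W_i$ on which the first coordinate of $X^{n-i}$ equals $p$. Its normal bundle is $p^*T_X$. The exceptional divisor of its blow-up is therefore $W_{i+1}$, and the normal bundle of this divisor is the tautological line bundle $M_{i+1}\subset p^*T_X$.

Starting from $W_0=X^{n+1}$, we apply Proposition \ref{prop:restr} $n$ times. We find that $Y=W_n=Y_n$ is Morse positive, and that $c_1(M_i)\in\cP(Y)$ for all $i$. The map $\bigoplus M_i\to p^*T_X$ is generically an isomorphism, so $p^*T_X$ is flagged. By Lemma \ref{lem:flag}, so is
$$
T_{Y/X}=\bigoplus_iM_i^{-1}\otimes(p^*T_X/M_i),
$$
and hence so is $T_Y$. Theorem D shows that $Y$ is Fujiki, and $X$ is Fujiki by (F1).
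\end{proof}

\subsection{Classes with a barrier}

The next argument is the usual comparison of masses of potentials that agree near their poles; see \cite{BEGZ10} and \cite[\S2.3]{BGL}.

\begin{lem}\label{lem:barrier}
Let $\theta$ be closed and let $u\in\PSH(\theta)$ be a barrier. Then $\int_X\theta_u^n\le\mv(\{\theta\})$.
\end{lem}

\begin{proof}
Changing the representative $\theta$ changes $u$ and $V=V_\theta$ by bounded functions. It is thus enough to prove $\int_X\theta_u^n\le\int_X\theta^n_+$. We may assume $u\le0$, so that $u\le V$.

Fix $C>0$, and set $w=\max(u,V-C)$. For $t$ large we have $\{u>V-C\}\subset\{V\ge-t\}$, so $w=V-C$ on the open set $\{V<-t\}$. Truncate $w$ and $V-C$ at a common level below $-t-C$. By Stokes' theorem, the signed Monge--Amp\`ere measures of the truncations have the same total mass. They agree on $\{V<-t\}$. By locality and Lemma \ref{lem:env},
$$
\int_{\{u>V-C\}}\theta_u^n\le\int_{\{V\ge-t\}}\theta_w^n=\int_{\{V\ge-t\}}\theta_V^n\le\int_X\theta^n_+.
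$$
Let $C\to\infty$.
\end{proof}

\begin{lem}\label{lem:log}
Let $\theta$ be closed. If $\p\le0$ satisfies $\theta_\p\ge c(1-\p)^{-1}\om$ with $c>0$, then $\{\theta\}$ admits a barrier, and $\int_X\theta_\p^n>0$.
\end{lem}

\begin{proof}
By \eqref{equ:kato}, $u=\p-\e\log(1-\p)$ is $\theta$-psh for small $\e>0$. Since $\p\le V_\theta$, we have $\log(1-\p)<C/\e$ on $\{u>V_\theta-C\}$. So $u$ is a barrier. The mass is positive because $(\theta_\p)_{ac}>0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem C]
Assume that $\alpha=\{\theta\}$ has a barrier $u_0\le0$ and contains a positive current $\theta_{u_1}$ of positive mass, with $u_1\le0$. Set $u=(u_0+u_1)/2$. Then $\{u>V_\theta-C\}\subset\{u_0>V_\theta-2C\}$, and $V_\theta\ge u_0$ is bounded on the latter set. So $u$ is a barrier. Moreover $\theta_u^n\ge2^{-n}\theta_{u_1}^n$. By Lemma \ref{lem:barrier}, $\mv(\alpha)>0$.

On $X^{n+1}$, with projections $p_i$, set $\tilde\theta=\sum p_i^*\theta$ and $\tilde u=\sum p_i^*u$. Since $V_{\tilde\theta}\ge\sum p_i^*V_\theta$ and $u\le V_\theta$, we have
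$$
\{\tilde u>V_{\tilde\theta}-C\}\subset\{u>V_\theta-C\}^{n+1}.
$$
So $\tilde u$ is a barrier. Its Monge--Amp\`ere measure is a positive multiple of the product of $n+1$ copies of $\theta_u^n$. By Lemma \ref{lem:barrier}, $X^{n+1}$ is Morse positive, and $X$ is Fujiki by Proposition \ref{prop:diag}.

Pulling back to a K\"ahler blow-up, we see that $\int_X\om_v^{n-1}\wedge\om$ is uniformly bounded over bounded $\om$-psh functions $v$. Proposition \ref{prop:pos} with $p=0$ then shows that $\alpha$ is big. Conversely, Lemma \ref{lem:log} applies to any big class. This proves (2).

If $X$ is Fujiki, it has a big class, and we have just seen that $X^{n+1}$ is then Morse positive. Together with Proposition \ref{prop:diag}, this proves (1).
\end{proof}

\begin{proof}[Proof of Theorem A]
A bounded potential is a barrier, so Theorem C(2) applies.
\end{proof}

\subsection{Threefolds}

The torsion term in the next proof is absorbed by the Cauchy--Schwarz inequality, in the manner of \cite{TW10}.

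\begin{lem}\label{lem:three}
Condition \eqref{equ:W} holds when $n=3$.
\end{lem}

\begin{proof}
The condition does not depend on $\om$, so we take $\om$ Gauduchon. By regularization we may assume that $u\le0$ is smooth. Set $S=2\om+\ddc u\ge\om$ and $g=-\log(1-u)$, so that
$$
\ddc g=\frac{\ddc u}{1-u}+dg\wedge d^cg.
$$
Since $d(S\wedge\om)=d\om\wedge(S+2\om)$, Stokes' theorem gives
$$
\int_X\frac{\ddc u\wedge S\wedge\om}{1-u}+\int_Xdg\wedge d^cg\wedge S\wedge\om\le\int_X|d^cg\wedge d\om\wedge(S+2\om)|.
$$
At a point, diagonalize $S$ with respect to $\om$, with eigenvalues $\mu_j\ge1$. The integrand on the right is at most $C\sum_{i\ne j}|\partial_ig|\,\mu_j\,\om^3$. The form $dg\wedge d^cg\wedge S\wedge\om$ is a fixed positive multiple of $\sum_{i\ne j}|\partial_ig|^2\mu_j\,\om^3$. Hence
$$
|d^cg\wedge d\om\wedge(S+2\om)|\le dg\wedge d^cg\wedge S\wedge\om+C\,S\wedge\om^2.
$$
As $\int_XS\wedge\om^2=2\int_X\om^3$, we conclude that $\int_X(1-u)^{-1}S^2\wedge\om\le C$.
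\end{proof}

\begin{lem}\label{lem:mono}
If \eqref{equ:W} holds, every closed positive $(1,1)$-current $T$ satisfies $\int_XT^n\le\mv(\{T\})$.
\end{lem}

\begin{proof}
Write $T=\theta_u$, where $\theta$ is any smooth representative and $u\le V=V_\theta$. Rescale $\om$ so that $\theta\le\om$. Fix $C>0$, and set
$$
w=\max(u,V-C),\qquad S=\sum_{j=0}^{n-1}\theta_w^j\wedge\theta_V^{n-1-j},\qquad\chi=\max(1+V/t,0).
$$
Then $-C\le w-V\le0$ and $\ddc\chi\ge-\om/t$. Also $\chi$ vanishes on the open set $\{V<-t\}$. We obtain
$$
\int_X\chi\,(\theta_w^n-\theta_V^n)=\int_X(w-V)\,\ddc\chi\wedge S\le\frac Ct\int_{\{V\ge-t\}}S\wedge\om.
$$
To justify the integration by parts, replace $V$ by $\max(V,-2t)$ throughout, including in $w$. All potentials become bounded, and by locality none of the three integrals changes.

Set $f=(V+w)/2$. The measure $S\wedge\om$ is bounded by a multiple of $\om_f^{n-1}\wedge\om$. By \eqref{equ:W}, applied to the truncations of $f$, the function $(1-f)^{-1}$ is integrable for the latter measure. Since $f\ge-t-C$ on $\{V\ge-t\}$, dominated convergence shows that the right side tends to $0$ as $t\to\infty$. With Lemma \ref{lem:env} we get
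$$
\int_{\{u>V-C\}}T^n\le\int_X\theta_w^n\le\int_X\theta_V^n\le\int_X\theta^n_+.
$$
Let $C\to\infty$, and take the infimum over $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{lem:three}, we may assume \eqref{equ:W}. The implication (i)$\Rightarrow$(ii) follows from $T^n\ge T_{ac}^n$, and (ii)$\Rightarrow$(iii) is Lemma \ref{lem:mono}. Assume (iii), and let $\theta\in\alpha$. Proposition \ref{prop:pos}, with $Z=\emptyset$ and $p=1$, gives $\p\le0$ with $\theta_\p\ge c(1-\p)^{-1}\om$. By Lemma \ref{lem:log} and Theorem C(2), $\alpha$ is big.

Finally, let $n=3$ and let $\alpha$ be nef. We use a computation similar to one in \cite{Chi16}. Take $\om$ Gauduchon, any $\theta\in\alpha$, and $\e>0$. As $\alpha$ is nef, the positive current $S=\theta+\e\om+\ddc V_{\theta+\e\om}$ has bounded potentials. By Stokes' theorem and Lemma \ref{lem:env},
$$
\alpha^3=\int_X(S-\e\om)^3\le\int_XS^3+3\e^2\int_XS\wedge\om^2\le\int_X(\theta+\e\om)^3_++O(\e^2).
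$$
Hence $\mv(\alpha)\ge\alpha^3$, and (iii) holds if $\alpha^3>0$.
\end{proof}

\end{document}
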